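\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\Alph{enumi})}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title[Gonality of $X_0(n)$]{Gonality and points of low degree on the quadratic dynatomic curves $X_0(n)$}
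\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quadratic polynomials $z^2+c$ with a marked cycle of length $n$ are parametrized by a curve $X_0(n)$. Doyle and Poonen bounded its gonality from below by a linear function of $n$ and from above by an exponential one. In this article, we determine the gonality exactly for all large $n$. It is attained by the trace of the cycle, whose degree is asymptotic to $2^{n-1}/n$, and every essentially different map to the line has asymptotically at least twice that degree. We also show that the least degree in which $X_0(n)$ has infinitely many algebraic points is asymptotic to $2^{n-1}/n$. The proofs identify the cusps with vertices of a discrete cube and combine a rank inequality with a Gaussian limit theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, let $c\in K$, and write $f_c(z):=z^2+c$. An {\bf $n$-cycle} of $f_c$ is the orbit of a point of exact period $n$ in $\overline K$. We call the cycle {\bf $K$-rational} if it is stable under $\Gal(\overline K/K)$; its individual points need not lie in $K$. The maps $f_c$ with a marked point of period $n$ are parametrized by a curve $X_1(n)$, and those with a marked $n$-cycle by a quotient $X_0(n)$ of $X_1(n)$. Both are smooth, projective and geometrically irreducible over $\QQ$. They are the dynamical counterparts of the classical modular curves of the same names, with rational cycles playing the role of rational isogenies.

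The {\bf gonality} $\gon(X)$ of a curve $X$ is the least degree of a nonconstant map $X_\CC\to\PP^1$. We write $\delta_K(X)$ for the least $e$ such that $X$ has infinitely many points of degree $e$ over $K$. Thus $\delta_\QQ(X_0(n))$ is the least $e$ for which rational $n$-cycles occur infinitely often over number fields of degree $e$. A map to $\PP^1$ defined over $K$ bounds $\delta_K(X)$ from above by its degree, and Frey \cite[Prop. 2]{frey} showed that $\delta_K(X)\ge\gon(X)/2$. For $X_0(n)$, Doyle and Poonen proved the following bounds and pointed out the gap between them.

\begin{thm}[{\cite[Thm. 1.4 and Rem. 1.6]{dp}}]\label{thm:dp}
As $n\to\infty$,
\[
\left(\tfrac14-o(1)\right)n\ \le\ \gon(X_0(n))\ \le\ (1+o(1))\,\frac{2^n}{n}.
\]
\end{thm}

Ji and Xie \cite{jx} have since shown that the gonality of dynatomic curves tends to infinity in every non-isotrivial one-parameter family of rational maps. For quadratic polynomials, the dynamical modular curves with marked preperiodic points that have infinitely many quadratic or cubic points are determined in \cite{dk,dg}. In the present article, we close the gap in Theorem~\ref{thm:dp}, and we show that for $X_0(n)$ the factor $2$ in Frey's inequality can be removed asymptotically.

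The {\bf trace} of a cycle is the sum of its points. It defines a function
\[
\tau:=z+f_c(z)+\cdots+f_c^{n-1}(z)\in\QQ(X_0(n)),
\]
which has long served as a coordinate in explicit work on these curves \cite{morton,fps,stoll}. We will see that its degree is
\[
t(n):=\frac1{2n}\sum_{d\mid n}\mu(n/d)\,(2^d-b_d)\sim\frac{2^{n-1}}n,
\]
where $b_d=\binom d{d/2}$ for even $d$ and $b_d=0$ for odd $d$. Our main result is as follows.

\begin{thm}\label{thm:main}
Let $0<\eps<1$. The following hold for all $n$ sufficiently large in terms of $\eps$.
\begin{enumerate}
\item Every nonconstant function in $\CC(X_0(n))$ of degree at most $(2-\eps)2^{n-1}/n$ is a fractional linear function of $\tau$. In particular,
\[
\gon(X_0(n))=t(n),
\]
and $\tau$ is the only map of this degree, up to automorphisms of $\PP^1$.
\item For every number field $K$, the curve $X_0(n)$ has only finitely many points of degree at most $(1-\eps)2^{n-1}/n$ over $K$, and it has infinitely many of degree $t(n)$.
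\end{enumerate}
Consequently $\delta_K(X_0(n))\sim 2^{n-1}/n$, uniformly in $K$.
\end{thm}

\begin{rem}
The constant $2$ in (A) is optimal, as the functions $c$ and $\tau^2$ show. Some small $n$ must be excluded: $t(5)=3$, whereas $X_0(5)$ has genus $2$ by \cite{fps}.
\end{rem}

The curve $X_1(n)$ is the main component of a complete intersection of $n-1$ quadrics in $\PP^n$; similar models of preimage curves appear in \cite{fhs}. Lazarsfeld \cite[Ex. 4.12]{laz} showed that a smooth complete intersection of this type has gonality at least $2^{n-2}$. Part (A) concerns functions on $X_1(n)$ of up to nearly four times that degree, and it has to use their invariance under the cyclic group, since $z+f_c(z)$ has degree asymptotic to $2^{n-2}$.

We study a function through its values at the cusps, which define a function $h$ on the cube $\{\pm1\}^n$. The degree of the original function bounds the extent to which multiplication by $h$ fails to preserve degrees of polynomials on the cube. Cyclic invariance allows us to pass to a Gaussian limit, where this bound says that a certain random function is rational of average degree less than $2$ on lines. That function must be constant or a ratio of two linear forms. The second case cannot occur, because each character of $\ZZ/n\ZZ$ appears only once among the linear forms.

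We describe the curves and their cusps in \S\ref{sec:curves}, and \S\ref{sec:cube} contains the tools we need for functions on the cube. The limiting argument is carried out in \S\ref{sec:limit}. In \S\ref{sec:proof} we prove the two parts of Theorem~\ref{thm:main}, as Propositions~\ref{prop:A} and~\ref{prop:B}. Three elementary lemmas on measurable functions are deferred to Appendix~\ref{app}.

\subsection*{A remark on effectivity}
The argument in \S\ref{sec:limit} uses compactness, so it gives no explicit threshold for $n$. We also do not decide whether $\delta_K(X_0(n))$ is exactly $t(n)$.

\section{Dynatomic curves and their cusps}\label{sec:curves}

We work over $\CC$ unless a number field is specified. We assume $n\ge3$ and set $N:=2^{n-1}$. Let $\Omega_n:=\{\pm1\}^{\ZZ/n\ZZ}$, with the uniform probability measure, and let $\sigma$ denote the cyclic shift of coordinates. A point of $\Omega_n$ is {\bf primitive} if its orbit under $\sigma$ has $n$ elements. Fewer than $2^{n/2+1}$ points are imprimitive.

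\subsection{A projective model}

The {\bf dynatomic polynomials} $\Phi_d\in\ZZ[z,c]$ are determined by the identities $f_c^n(z)-z=\prod_{d\mid n}\Phi_d(z,c)$. The plane curve $Y_1(n)$ defined by $\Phi_n=0$ is smooth, by a theorem of Douady and Hubbard, and irreducible, by a theorem of Bousch \cite{bousch}; see \cite{bt} for proofs of both. Its smooth completion is $X_1(n)$. The map $(z,c)\mapsto(f_c(z),c)$ is an automorphism of order $n$, with quotient $X_0(n)$. The points of $X_1(n)\setminus Y_1(n)$, and their images on $X_0(n)$, are the {\bf cusps}.

Give $\PP^n$ the coordinates $w$ and $x_k$, for $k\in\ZZ/n\ZZ$, and let $C\subset\PP^n$ be the subscheme
\[
x_k^2-x_{k+1}w=x_0^2-x_1w\qquad(1\le k\le n-1).
\]
On the chart $w=1$, set $z=x_0$ and $c=x_1-x_0^2$. The equations become $x_{k+1}=f_c(x_k)$, so this part of $C$ is isomorphic to the plane curve $f_c^n(z)=z$, and the automorphism above is $\sigma$. Let $X\subset C$ be the closure of $Y_1(n)$, and let $X'$ be the union of the other components.

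\begin{lem}\label{lem:model}\mbox{}
\begin{enumerate}
\item The scheme $C$ is a reduced complete intersection curve, and $X\cong X_1(n)$. The cusps of $X$ are the points $[x]:=(0:x_0:\cdots:x_{n-1})$ with $x\in\Omega_n$ primitive.
\item The scheme $X\cap X'$ contains no cusp and has length at most $n2^{n/2}$.
\item The poles of $\tau$ on $X$ are simple, and they are the cusps $[x]$ with $\sum x_k\ne0$. Their number is $nt(n)=(1-o(1))N$.
\end{enumerate}
\end{lem}

\begin{proof}
The affine part of $C$ is reduced, since $f_c^n(z)-z$ is monic in $z$ and separable at $c=0$. The section $w=0$ is defined by $x_k^2=x_0^2$, so it consists of the $N$ reduced points $[x]=[-x]$ with $x\in\Omega_n$. Thus $C$ is a complete intersection curve, smooth and transverse to $w=0$ at these points. In particular $X$ is smooth. For each proper divisor $d$ of $n$, the subscheme of $C$ on which $x_{k+d}=x_k$ for all $k$ is the analogous curve for period $d$, and $X'$ is the union of these curves. Hence $[x]\in X'$ if and only if $x$ is imprimitive. This proves (A), and it shows that $\deg X'\le2^{n/2}$.

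Write $f_c^n(z)-z=\Phi_n\Psi$. The derivative of this polynomial with respect to $z$ is $2^nx_0\cdots x_{n-1}-1$, and it lies in the ideal $(\Phi_n,\Psi)$. Therefore $X\cap X'$ is a subscheme of the intersection of $X'$ with the hypersurface $2^nx_0\cdots x_{n-1}=w^n$. This hypersurface misses every point $[x]$, so (B) follows from B\'ezout's theorem.

The first assertion of (C) holds because $\tau=(\sum x_k)/w$. For $d\mid n$, exactly $2^d-b_d$ points of $\Omega_n$ are fixed by $\sigma^d$ and have nonzero sum. M\"obius inversion gives the count.
\end{proof}

\subsection{Values at the cusps}

For $S\subseteq\ZZ/n\ZZ$, put $x^S:=\prod_{k\in S}x_k$. These monomials form an orthonormal basis of $L^2(\Omega_n)$, and we write $h=\sum_S\widehat h(S)x^S$ for a function $h:\Omega_n\to\CC$. The restrictions to $\Omega_n$ of the homogeneous forms of degree $j$ make up the space
\[
P_j:=\operatorname{span}\{x^S:\ |S|\le j,\ |S|\equiv j \bmod 2\}.
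\]
We call $h$ {\bf even} if $h(-x)=h(x)$, and {\bf invariant} if $h\circ\sigma=h$.

\begin{defn}
The {\bf defect} of an even function $h:\Omega_n\to\CC$ is
\[
\rho(h):=\sum_{j\ge0}\dim\,(P_j+hP_j)/P_j.
\]
The terms with $j\ge n$ vanish.
\end{defn}

\begin{prop}\label{prop:defect}
Let $u\in\CC(X)$ have no pole at a cusp. Set $h(x):=u([x])$ for primitive $x\in\Omega_n$, and $h(x):=0$ otherwise. Then
\[
\rho(h)\le\deg u+n2^{n/2}.
\]
\end{prop}

\begin{proof}
Let $Z$ be the sum of the polar divisor of $u$ and the divisor $X\cap X'$ on $X$. Regard $Z$ as a subscheme of $\PP^n$, and let $I$ be its saturated ideal in $R:=\CC[w,x_0,\dots,x_{n-1}]$. If $s\in I_j$, then $us$ is a section of $\calO_X(j)$ vanishing on $X\cap X'$, so it extends by zero to a section of $\calO_C(j)$. Since $C$ is a complete intersection, this section is the restriction of a form of degree $j$. Evaluating at the points of $\Omega_n$, we find that $h\cdot s|_{\Omega_n}\in P_j$.

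It follows that the surjection $R_j\to(P_j+hP_j)/P_j$ given by $s\mapsto h\cdot s|_{\Omega_n}$ kills $I_j+wR_{j-1}$. Hence $\rho(h)\le\dim R/(I,w)$. As $Z$ misses the hyperplane $w=0$, the element $w$ is not a zero divisor on $R/I$, and so $\dim R/(I,w)=\deg Z$. Now apply Lemma~\ref{lem:model}(B).
\end{proof}

\section{Functions on the discrete cube}\label{sec:cube}

\subsection{The defect as a rank}

We begin with the formal properties of the defect.

\begin{lem}\label{lem:formal}
Let $h$ and $h'$ be even functions. Then $\rho(hh')\le\rho(h)+\rho(h')$ and $\rho(\overline h)=\rho(h)$. If $\gamma$ is a fractional linear transformation and $\gamma\circ h$ omits the value $\infty$, then $\rho(\gamma\circ h)=\rho(h)$.
\end{lem}

\begin{proof}
The $j$th term of $\rho(h)$ is the codimension in $P_j$ of $\{s\in P_j:hs\in P_j\}$, which gives the first assertion. The second holds because $P_j$ is closed under conjugation. The last is clear for affine $\gamma$, and for $\gamma(z)=1/z$ it follows from $h(P_j+h^{-1}P_j)=P_j+hP_j$. Any other $\gamma$ has the form $a+b/(z-z_0)$, where $z_0$ is not a value of $h$.
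\end{proof}

We identify a function with the corresponding multiplication operator on $L^2(\Omega_n)$. For $\theta\in\RR$, let $U_\theta$ be the unitary operator $x^S\mapsto e^{i|S|\theta}x^S$, and set $h[\theta]:=U_\theta hU_\theta^{-1}$. If $h$ is even, then
\[
h[\theta]=\sum_{l\in\ZZ}e^{2il\theta}h_l,
\]
where $h_l$ is the part of the operator $h$ that raises $|S|$ by $2l$.

\begin{lem}\label{lem:hankel}
Let $h$ be an even function.
\begin{enumerate}
\item The block Hankel matrices $H^+:=(h_{r+s+1})_{r,s\ge0}$ and $H^-:=(h_{-r-s-1})_{r,s\ge0}$ both have rank $\rho(h)$.
\item If $|h|\le1$, then $\sum_S|S|^{1/2}|\widehat h(S)|^2\le7\cdot2^{-n}\rho(h)$.
\item Let $z_p=e^{2i\theta_p}$ and $y_q=e^{2i\theta_q'}$, for $1\le p,q\le m$, be distinct. Then the block matrix
\[
\left(\frac{h[\theta_p]-h[\theta'_q]}{z_p-y_q}\right)_{p,q}
\]
has rank at most $2\rho(h)$.
\end{enumerate}
\end{lem}

\begin{proof}
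The matrix of $h$ in the monomial basis has entries $\widehat h(T\triangle T')$. It is symmetric, so $H^-$ is the transpose of $H^+$. The entry of $H^+$ in row $(r,T')$ and column $(s,T)$ vanishes unless $|T'|-2r-2=|T|+2s$. Sorting by this common value $j$, we see that $H^+$ is the orthogonal sum of the maps $P_j\to P_j^\perp$ obtained by multiplying by $h$ and projecting. This proves (A).

If $|h|\le1$, the same description shows that $H^+$ has operator norm at most $1$. The sum of the squared absolute values of its entries is then at most its rank, so
\[
\sum_S|\widehat h(S)|^2\sum_T\tfrac12\max\{|T\triangle S|-|T|,0\}\le\rho(h).
\]
For uniformly random $T$, the variable $W=|T\triangle S|-|T|$ is a sum of $|S|$ independent signs, and the inner sum is $2^{n-2}\EE|W|$. By H\"older's inequality, $\EE|W|\ge(\EE W^2)^{3/2}(\EE W^4)^{-1/2}\ge(|S|/3)^{1/2}$. This proves (B).

For $l\ge1$ we have
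\[
\frac{z^l-y^l}{z-y}=\sum_{r+s+1=l}z^ry^s,\qquad
\frac{z^{-l}-y^{-l}}{z-y}=-\sum_{r+s+1=l}z^{-r-1}y^{-s-1}.
\]
The matrix in (C) is therefore the sum of a matrix that factors through $H^+$ and one that factors through $H^-$.
\end{proof}

Matrices of divided differences as in (C) are called {\bf Loewner matrices}. Their relation to Hankel matrices and to degrees of rational functions is classical; see \cite{aa}.

\subsection{An invariance principle}

The operators $h[\theta]$ for different $\theta$ do not commute. For invariant functions, however, they behave like commuting random variables when $n$ is large. The next lemma is a variant of the invariance principle of Mossel, O'Donnell and Oleszkiewicz \cite{moo}, and we prove it by their replacement argument. For linear polynomials, compare Kuperberg's tracial central limit theorem \cite{kup}.

We extend each function on $\Omega_n$ to $\RR^n$ by its multilinear expansion. The letter $g$, with or without decorations, denotes a standard Gaussian vector in $\RR^n$. The monomials $g^S$ are again orthonormal. We write $\tr:=2^{-n}\Tr$ for the normalized trace on $L^2(\Omega_n)$.

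\begin{lem}\label{lem:invariance}
Fix $M>0$ and $\theta_1,\dots,\theta_m\in\RR$. Let $p_1,\dots,p_m$ be real invariant functions on $\Omega_n$ with $\sum_S|S|^{1/2}\widehat p_q(S)^2\le M$, and let $g,g'$ be independent. Then, as $n\to\infty$,
\[
\tr\Big(e^{ip_1}[\theta_1]\cdots e^{ip_m}[\theta_m]\Big)-\EE\prod_{q=1}^m e^{ip_q(g\cos\theta_q+g'\sin\theta_q)}\longrightarrow0,
\]
uniformly in the $p_q$.
\end{lem}

\begin{proof}
Discarding the terms of degree greater than $D$ changes $p_q$ by at most $M^{1/2}D^{-1/4}$ in $L^2$, both on the cube and in Gaussian space. All factors are unitary, so each of the two expressions changes by at most $mM^{1/2}D^{-1/4}$. We may thus assume that $\deg p_q\le D$ for a fixed $D$.

Write $L^2(\Omega_n)=(\CC^2)^{\otimes n}$. The operator $x_k[\theta]$ acts on the $k$th factor by $\left(\begin{smallmatrix}0&e^{-i\theta}\\ e^{i\theta}&0\end{smallmatrix}\right)$, and $e^{ip}[\theta]=\exp\big(ip(x_0[\theta],\dots,x_{n-1}[\theta])\big)$. We work with random matrices and the tracial state $\EE\tr$. For one index $k$ at a time, we replace the operators $x_k[\theta]$ by the $k$th coordinate of $g\cos\theta+g'\sin\theta$. It suffices to show that each replacement changes the state of the product by $O(n^{-3/2})$.

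Fix $k$, and let $y_q$ denote the $k$th variable at the angle $\theta_q$, either before or after the replacement. In both cases
\begin{equation}\label{eq:moments}
\EE\tr y_q=0,\qquad \EE\tr(y_qy_{q'})=\cos(\theta_q-\theta_{q'}).
\end{equation}
Write $p_q=A_q+y_qB_q$, where $A_q$ and $B_q$ involve only the other variables. The variables at a single angle are self-adjoint and commute, and they are jointly distributed as independent signs and standard Gaussians. The state of the product is therefore $G(1)$, where
\[
G(t):=\EE\tr\prod_{q=1}^m e^{iA_q}e^{ity_qB_q}.
\]
By \eqref{eq:moments} and the independence of the $k$th site from the others, the replacement does not change $G(0)$, $G'(0)$ or $G''(0)$. The derivative $G'''(t)$ is a sum of $m^3$ terms, each the state of a product of unitaries and three factors $y_qB_q$. H\"older's inequality for traces gives $|G'''(t)|\le m^3\max_q\|y_qB_q\|_3^3$. Bonami's inequality \cite[\S9.1]{od} states that $\|p\|_4\le3^{D/2}\|p\|_2$ for a multilinear polynomial $p$ of degree at most $D$ in independent signs and Gaussians. Finally, by invariance,
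\[
\|y_qB_q\|_2^2=\sum_{S\ni k}\widehat p_q(S)^2=\frac1n\sum_S|S|\,\widehat p_q(S)^2\le\frac{MD^{1/2}}n.
\]
Thus $G'''=O(n^{-3/2})$, and Taylor's theorem completes the proof.
\end{proof}

\section{Invariant functions of small defect}\label{sec:limit}

This section is devoted to the following theorem.

\begin{thm}\label{thm:cube}
Let $0<\eps<1$, and let $n$ be sufficiently large. If $h:\Omega_n\to\CC$ is even and invariant, and $\rho(h)\le(2-\eps)N$, then $h$ is constant on a set of measure greater than $1-\eps$.
\end{thm}

For functions with only two values, this is closely related, through Lemma~\ref{lem:hankel}(B), to Bourgain's theorem on Fourier tails \cite{bourgain}. The circles $g\cos\theta+g'\sin\theta$ are also used in the proof of that theorem given in \cite{kko}.

We suppose that there are counterexamples $h_n$ for infinitely many $n$ and derive a contradiction. We pass to subsequences freely.

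\subsection{The limit process}

By Lemma~\ref{lem:formal}, we may compose $h_n$ with fractional linear transformations. Among the closed discs in $\CC$ that contain $h_n$ with probability greater than $1-\eps$, choose one of least radius. The radius is positive, since $h_n$ is a counterexample, so we may arrange that this is the unit disc. We may also assume that the laws of the $h_n$ converge weakly to a measure $\nu$ on $\PP^1(\CC)$.

The measure $\nu$ is not a point mass. Otherwise its atom would lie in the unit disc, and the disc of radius $1/2$ about the atom would contain $h_n$ with probability tending to $1$. Now choose a point which is neither an atom of $\nu$ nor a value of any $h_n$, and move it to $\infty$. After this, $\nu$ is a probability measure on $\CC$.

The functions $\alpha(z):=1/(1+|z|^2)$ and $\beta(z):=z\alpha(z)$ define a homeomorphism $\iota=(\alpha,\beta)$ from $\PP^1(\CC)$ onto a sphere in $\RR\times\CC$. Let $s_n=(\alpha_n,\beta_n)$ be the function $\iota\circ h_n$ on $\Omega_n$, extended multilinearly to $\RR^n$. Lemma~\ref{lem:formal} gives $\rho(\alpha_n)\le2\rho(h_n)$ and $\rho(\beta_n)\le3\rho(h_n)$, so by Lemma~\ref{lem:hankel}(B),
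\begin{equation}\label{eq:tail}
\sum_S|S|^{1/2}|\widehat s_n(S)|^2\le35.
\end{equation}

Let $g_1,\dots,g_4$ be independent, and set $g_a:=a_1g_1+\cdots+a_4g_4$ for each unit vector $a\in\RR^4$. Since $s_n$ is even, $s_n(g_a)$ depends only on the class of $a$ in $\PP^3(\RR)$. These variables are bounded in $L^2$. If $\langle a,b\rangle\ge0$, then \eqref{eq:tail} gives
\[
\EE|s_n(g_a)-s_n(g_b)|^2=2\sum_S\big(1-\langle a,b\rangle^{|S|}\big)|\widehat s_n(S)|^2\le70\,(1-\langle a,b\rangle)^{1/2}.
\]
By a diagonal argument, we may assume that all finite-dimensional distributions of the processes $a\mapsto s_n(g_a)$ converge. The limit process is continuous in probability, so it has a jointly measurable version.

Lemma~\ref{lem:invariance} applies to $\lambda\circ s_n$ for every real linear functional $\lambda$. The case $m=1$ shows that $s_n(g_a)$ has the same limiting law as $s_n$ has on the cube, namely $\iota_*\nu$. We may therefore write the limit process as $\iota\circ F$, where $F$ is a measurable random function $\PP^3(\RR)\to\CC$. It has the following properties:
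\begin{itemize}
\item[(i)] Each $F(a)$ has law $\nu$, and the finite-dimensional distributions of $F$ are invariant under $O(4)$.
\item[(ii)] The restrictions of $F$ to orthogonal subspaces are independent.
\item[(iii)] Write $F_\theta:=F(\cos\theta,\sin\theta,0,0)$. For all continuous functions $\psi_1,\dots,\psi_m$ on $\PP^1(\CC)$,
\[
\tr\prod_{q=1}^m(\psi_q\circ h_n)[\theta_q]\longrightarrow\EE\prod_{q=1}^m\psi_q(F_{\theta_q}).
\]
\end{itemize}
The invariance in (i) and the independence in (ii) are inherited from the vectors $g_a$. Property (iii) holds for the functions $\psi_q=e^{i\lambda_q\circ\iota}$ by Lemma~\ref{lem:invariance}, and linear combinations of these are uniformly dense.

\subsection{The limit is a ratio of linear forms}

A measurable function on a real projective line has {\bf degree $r$} if it agrees almost everywhere with a rational function of degree $r$ with complex coefficients. If there is no such $r$, its degree is $\infty$. On the line of points $(\cos\theta:\sin\theta)$, we may compute degrees in the coordinate $e^{2i\theta}$, which is a fractional linear function of $\tan\theta$.

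By Lemma~\ref{lem:loewner}, the degree of $F$ on a line $L$ is almost surely determined by the values of $F$ at a sequence of independent uniform points of $L$. Thus (i) and (ii) apply to the random variables $\deg F|_L$.

\begin{lem}\label{lem:mean}
For every line $L\subset\PP^3(\RR)$, we have $\EE\deg F|_L\le2-\eps$.
\end{lem}

\begin{proof}
By (i), it is enough to consider $\theta\mapsto F_\theta$. Fix $z_p$ and $y_q$ as in Lemma~\ref{lem:hankel}(C), and take the Loewner matrix of $h_n$. Multiply its $p$th block row on the left by $\alpha_n[\theta_p]$, and its $q$th block column on the right by $\alpha_n[\theta'_q]$. This produces the matrix
\[
M_n:=\left(\frac{\beta_n[\theta_p]\,\alpha_n[\theta_q']-\alpha_n[\theta_p]\,\beta_n[\theta_q']}{z_p-y_q}\right)_{p,q},
\]
whose norm is bounded independently of $n$, and which satisfies $2^{-n}\rk M_n\le2-\eps$. Let $M$ be the random $m\times m$ matrix with entries
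\[
\alpha(F_{\theta_p})\,\frac{F_{\theta_p}-F_{\theta'_q}}{z_p-y_q}\,\alpha(F_{\theta'_q}).
\]
By (iii), $2^{-n}\Tr(M_n^*M_n)^k\to\EE\Tr(M^*M)^k$ for every $k\ge0$. Hence $2^{-n}$ times the eigenvalue counting measure of $M_n^*M_n$ converges weakly to the expected eigenvalue counting measure of $M^*M$. The mass of the open set $(0,\infty)$ cannot increase in a weak limit, so $\EE\rk M\le2-\eps$.

Since $\alpha$ does not vanish on $\CC$, the rank of $M$ is that of the Loewner matrix of $F$. Now choose the $z_p$ and $y_q$ independently and uniformly, let $m\to\infty$, and apply Lemma~\ref{lem:loewner} and monotone convergence.
\end{proof}

\begin{lem}\label{lem:ratio}
Almost surely, the restriction of $F$ to the plane $a_4=0$ agrees almost everywhere with a nonconstant ratio of two complex linear forms.
\end{lem}

\begin{proof}
Let $e_1,\dots,e_4$ be the standard basis, let $L_{pq}$ be the line through $e_p$ and $e_q$, and set $d(L):=\min\{2,\deg F|_L\}$. By Lemma~\ref{lem:mean}, almost surely $F$ has finite degree on almost every line of the plane. Lemma~\ref{lem:plane} then shows that $d$ takes a single value on almost all of these lines. In particular, $d(kL_{12})=d(kL_{13})$ for almost every $k\in O(3)$. By Fubini's theorem and (i), we have $d(L_{12})=d(L_{13})$ almost surely. By symmetry, also $d(L_{13})=d(L_{34})$ almost surely.

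The variables $d(L_{12})$ and $d(L_{34})$ are independent by (ii), so $d(L_{12})$ is almost surely constant. By Lemma~\ref{lem:mean}, the constant is $0$ or $1$. If it were $0$, then $F(ke_1)=F(ke_2)$ for almost every $k$, and so $F(e_1)=F(e_2)$ almost surely. These variables are independent with law $\nu$, which is not a point mass, so this is impossible. The constant is therefore $1$, and the second assertion of Lemma~\ref{lem:plane} applies.
\end{proof}

\subsection{The action of the shift}

We now recover the two linear forms on $\RR^n$ and show that they are incompatible with invariance.

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
The rational function $\phi_n:=\beta_n/\alpha_n$ on $\RR^n$ is nonconstant and $\sigma$-invariant, and the finite-dimensional distributions of $\phi_n(g_a)$ converge to those of $F$. Write $y\oplus y':=(y+y')/\sqrt2$ for vectors $y$ and $y'$, and define
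\[
v_n(y,y'):=\frac{\phi_n(y\oplus y')-\phi_n(y')}{\phi_n(y)-\phi_n(y\oplus y')}\cdot\big(\phi_n(y),1\big)\in\CC^2.
\]
If $\phi_n$ is replaced here by a nonconstant ratio $\xi/\eta$ of linear forms, the right side becomes $(\xi(y),\eta(y))/\eta(y')$. Let $v$ be the same expression formed from $F$. By Lemma~\ref{lem:ratio}, almost surely and for almost every orthonormal frame $(a,b,b')$ of $\RR^3$, the following quantities are defined and satisfy
\[
v(a\oplus b,b')=v(a,b')\oplus v(b,b'),\qquad\det\big(v(a,b'),v(b,b')\big)\ne0.
\]
By Fubini's theorem and (i), this holds almost surely for the frame $(e_1,e_2,e_3)$. The continuous mapping theorem now shows that
\[
\Delta_n:=\min\big\{1,\ |v_n(g_1\oplus g_2,g_3)-v_n(g_1,g_3)\oplus v_n(g_2,g_3)|\big\}
\]
satisfies $\EE\Delta_n\to0$, and that the sequence
\[
\Gamma_n:=|v_n(g_1,g_3)|+\big|\det\big(v_n(g_1,g_3),v_n(g_2,g_3)\big)\big|^{-1}
\]
is tight. Choose an unbounded nondecreasing function $\Lambda\ge0$ for which $\EE\Lambda(\Gamma_n)$ is bounded. By Markov's inequality, for each $n$ we may fix a value of $g_3$ at which the conditional expectations of $\Delta_n$ and $\Lambda(\Gamma_n)$ are at most three times their means. With these values fixed, $\Delta_n$ still tends to $0$ in probability and $\Gamma_n$ is still tight. We drop $g_3$ from the notation.

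Apply Lemma~\ref{lem:linear} to the four real components of $v_n$. We obtain complex linear forms $\ell_n,\ell_n'$ on $\RR^n$, bounded in $L^2$, such that $v_n(g)-(\ell_n(g),\ell'_n(g))\to0$ in probability. Since $\Gamma_n$ is tight,
\begin{equation}\label{eq:indep}
\liminf_{n\to\infty}\EE\,|\ell_n(g_1)\ell'_n(g_2)-\ell_n(g_2)\ell'_n(g_1)|^2>0.
\end{equation}

On the other hand, for $r\in\ZZ/n\ZZ$ the vectors $v_n(\sigma^rg)$ and $v_n(g)$ are both multiples of $(\phi_n(g),1)$. As $\sigma^rg$ has the same law as $g$, the quadratic forms
\[
Q_{n,r}(g):=\ell_n(\sigma^rg)\ell'_n(g)-\ell_n(g)\ell'_n(\sigma^rg)
\]
tend to $0$ in probability, uniformly in $r$. They are bounded in $L^4$, so
\begin{equation}\label{eq:small}
\max_r\EE|Q_{n,r}(g)|^2\longrightarrow0.
\end{equation}

The complex linear forms have an orthonormal basis $(\lambda_\chi)$, indexed by the characters of $\ZZ/n\ZZ$, with $\lambda_\chi\circ\sigma^r=\chi(r)\lambda_\chi$. Write $\ell_n=\sum a_\chi\lambda_\chi$ and $\ell'_n=\sum b_\chi\lambda_\chi$. Then
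\[
Q_{n,r}=\frac12\sum_{\chi,\psi}\big(\chi(r)-\psi(r)\big)(a_\chi b_\psi-a_\psi b_\chi)\,\lambda_\chi\lambda_\psi.
\]
The variance of a quadratic form in $g$ is twice the squared Hilbert--Schmidt norm of its symmetric matrix, and this norm is unchanged by a unitary change of basis. For $\chi\ne\psi$, the average of $|\chi(r)-\psi(r)|^2$ over $r$ is $2$. Therefore
\[
\frac1n\sum_r\EE|Q_{n,r}(g)|^2\ \ge\ \sum_{\chi,\psi}|a_\chi b_\psi-a_\psi b_\chi|^2
=\EE\,|\ell_n(g_1)\ell'_n(g_2)-\ell_n(g_2)\ell'_n(g_1)|^2.
\]
Thus \eqref{eq:indep} and \eqref{eq:small} contradict each other.
\end{proof}

\section{Maps and points of low degree on $X_0(n)$}\label{sec:proof}

We return to the curves. A function of degree $e$ on $X_0(n)$ is the same thing as a $\sigma$-invariant function of degree $ne$ on $X_1(n)$. Recall that $X_1(n)$ has at most $N$ cusps.

\begin{cor}\label{cor:cusps}
Let $0<\kappa<1$, and let $n$ be sufficiently large. Every $\sigma$-invariant function on $X_1(n)$ of degree at most $(2-\kappa)N$ takes some value in $\PP^1(\CC)$ at no fewer than $(1-\kappa)N$ cusps.
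\end{cor}

\begin{proof}
After a fractional linear transformation, the function has no pole at a cusp. Proposition~\ref{prop:defect} gives an even invariant function $h$ with $\rho(h)\le(2-\kappa+o(1))N$. Apply Theorem~\ref{thm:cube} with $\eps=\kappa/2$, and note that the imprimitive points of $\Omega_n$ have measure $o(1)$.
\end{proof}

We now prove the two parts of Theorem~\ref{thm:main}. In both statements, $0<\eps<1$ is fixed and $n$ is sufficiently large in terms of $\eps$.

\begin{prop}\label{prop:A}
Every nonconstant $\sigma$-invariant function $u$ on $X_1(n)$ of degree at most $(2-\eps)N$ is a fractional linear function of $\tau$. In particular, $\gon(X_0(n))=t(n)$.
\end{prop}

\begin{proof}
Set $\kappa:=\eps/10$. By Corollary~\ref{cor:cusps}, after a fractional linear transformation we may assume that $u$ has poles at no fewer than $(1-\kappa)N$ cusps. The same is true of $\tau$, by Lemma~\ref{lem:model}(C). Let $B$ be the reduced divisor of cusps that are poles of both functions, and write the polar divisor of $u$ as $B+R$. Then
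\[
\deg B\ge(1-2\kappa)N,\qquad\deg R\le(1-8\kappa)N.
\]

The polar divisor of $u/\tau$ is at most the sum of $R$ and the zero divisor of $\tau$, so $\deg(u/\tau)\le(2-8\kappa)N$. By Corollary~\ref{cor:cusps}, $u/\tau$ takes a single value $\lambda$ on a subset $B'\subseteq B$ of at least $(1-3\kappa)N$ cusps. The poles of $u/\tau$ in $B$ lie in the support of $R$, which is too small to contain $B'$. Hence $\lambda\ne\infty$.

Since the poles of $\tau$ are simple, $u-\lambda\tau=\tau\cdot(u/\tau-\lambda)$ is regular on $B'$. Its polar divisor is at most the sum of $R$ and the cusps outside $B'$, so its degree is at most $(1-5\kappa)N$. By Corollary~\ref{cor:cusps} once more, it takes some value at no fewer than $(1-\kappa)N$ points. This exceeds its degree, so $u-\lambda\tau$ is constant. The last assertion follows because $\tau$ has degree $nt(n)\le N$ on $X_1(n)$.
\end{proof}

For the arithmetic statement, let $W_e\subseteq\Pic^e(X_0(n))$ denote the variety of effective divisor classes of degree $e$. We use Faltings' theorem \cite[Thm. 1]{faltings}: a closed subvariety of an abelian variety over a number field has finitely many rational points if, geometrically, it contains no translate of a nonzero abelian subvariety. The construction of linear series of degree $2e$ from an abelian variety in $W_e$ goes back to \cite{ah,frey}, and the descent to a smaller $e$ follows the pattern of \cite{dkl,sv}.

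\begin{prop}\label{prop:B}
Let $K$ be a number field. Then $X_0(n)$ has only finitely many points of degree at most $(1-\eps)N/n$ over $K$, and it has infinitely many of degree $t(n)$.
\end{prop}

\begin{proof}
The second assertion follows from Hilbert's irreducibility theorem, applied to $\tau$.

We claim that for $e\le(1-\eps)N/n$, the variety $W_e$ contains no translate of a nonzero abelian subvariety over $\CC$. Suppose to the contrary that $D+A\subseteq W_e$, with $e$ minimal. For each point $P$ of $X_0(n)$, the set
\[
A_P:=\{a\in A: D+a-P\in W_{e-1}\}
\]
is closed, and it is a proper subset of $A$ by minimality. Given $b\in A$, choose $a$ outside $A_P\cup(b-A_P)$. Adding effective divisors in the classes $D+a$ and $D+b-a$, we get a member of $|2D+b|$ that does not contain $P$. Thus $|2D+b|$ has no base point, and there is a map $X_0(n)\to\PP^1$ of degree $2e$ whose fibers lie in $|2D+b|$.

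On $X_1(n)$ this map has degree $2ne\le(2-2\eps)N$. By Corollary~\ref{cor:cusps} with $\kappa=\eps/2$, one of its fibers on $X_0(n)$ contains at least $(1-\kappa)N/n>e$ distinct cusps. Hence $A$ is covered by the closed sets
\[
\{b\in A:2D+b-B\in W_{e-1}\},
\]
where $B$ ranges over the finitely many sums of $e+1$ distinct cusps. Since $A$ is irreducible, one of these sets is all of $A$. This contradicts the minimality of $e$ and proves the claim.

The cusps are rational, so $\Pic^e(X_0(n))$ is isomorphic over $\QQ$ to the Jacobian. By the claim and Faltings' theorem, $W_e(K)$ is finite for $e\le(1-\eps)N/n$. Such an $e$ is less than $t(n)=\gon(X_0(n))$, so distinct effective divisors of degree $e$ have distinct classes. There are therefore only finitely many $K$-rational effective divisors of degree $e$.
\end{proof}

\appendix
\section{Three lemmas on measurable functions}\label{app}

This appendix contains the lemmas quoted in \S\ref{sec:limit}. The first is a measurable form of the classical rank criterion for Loewner matrices \cite{aa}.

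\begin{lem}\label{lem:loewner}
Let $\phi$ be a measurable complex function on the unit circle, and let $z_p$ and $y_q$, for $p,q\ge1$, be independent uniform points. Then, almost surely, the infinite matrix with entries $(\phi(z_p)-\phi(y_q))/(z_p-y_q)$ has rank $\deg\phi$.
\end{lem}

\begin{proof}
Suppose that $\phi=P/Q$ almost everywhere, where $P$ and $Q$ have degree at most $r$. Then $(P(z)Q(y)-Q(z)P(y))/(z-y)$ is a polynomial of degree less than $r$ in $z$, so the rank is at most $r$.

Conversely, suppose that the rank is at most $r$ with positive probability. Then we can fix distinct $y_1,\dots,y_{r+1}$ so that, with positive probability, the values of
\[
V(z):=\left(\frac{\phi(z)-\phi(y_q)}{z-y_q}\right)_{q\le r+1}
\]
at the points $z_p$ fail to span $\CC^{r+1}$. These values are almost surely dense in the support of the law of $V$, so that support lies in a hyperplane. Thus there is a nonzero vector $(\lambda_q)$ such that
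\[
\phi(z)\sum_q\frac{\lambda_q}{z-y_q}=\sum_q\frac{\lambda_q\phi(y_q)}{z-y_q}
\]
almost everywhere. Clearing denominators gives $\deg\phi\le r$.
\end{proof}

\begin{lem}\label{lem:plane}
Let $\phi:\PP^2(\RR)\to\CC$ be measurable and of finite degree on almost every line. Then $\min\{2,\deg\phi|_L\}$ takes the same value for almost every line $L$. If this value is $1$, then $\phi$ agrees almost everywhere with a nonconstant ratio of linear forms.
\end{lem}

\begin{proof}
We may assume that, for $d=0$ or $d=1$, the lines on which $\phi$ has degree $d$ have positive measure. By Fubini's theorem, they have positive measure in the pencil through some point. Choose affine coordinates $(s,t)$ in which the lines of this pencil are vertical. Then $\phi(s,\cdot)$ has degree $d$ for all $s$ in a set $E$ of positive measure.

By Fubini's theorem again, almost every triple of lines $t=l_q(s)$, $q=1,2,3$, has the following two properties. First, $\phi(s,l_q(s))$ agrees almost everywhere with a rational function $r_q(s)$. Second, for almost every $(s,t)\in E\times\RR$, some rational function of degree $d$ takes
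\[
l_1(s),\ l_2(s),\ l_3(s),\ t\qquad\text{to}\qquad r_1(s),\ r_2(s),\ r_3(s),\ \phi(s,t).
\]
Fix three distinct such lines. If $d=0$, then $\phi(s,t)=r_1(s)$ at these points $(s,t)$. If $d=1$, the two quadruples have the same cross-ratio, and we can solve for $\phi(s,t)$. In either case $\phi$ agrees with a rational function $R(s,t)$ on a set of positive measure.

On almost every line, both $\phi$ and $R$ are rational, so the set where they agree is null or conull in that line. Up to equivalence of measures, choosing two independent points of the plane is the same as choosing a line and then two independent points on it. Hence, for almost every pair of points, $\phi=R$ holds at both or at neither. It follows that $\phi=R$ almost everywhere. Write $R$ as a ratio of coprime forms. Its restriction to almost every line has the same degree as these forms, so that degree is $d$, and both assertions follow.
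\end{proof}

The last lemma rests on the functional equation in P\'olya's characterization of the normal law \cite{polya}. As before, $y\oplus y'=(y+y')/\sqrt2$, and $g,g'$ are independent.

\begin{lem}\label{lem:linear}
Let $v_n:\RR^n\to\RR$ be measurable functions, given for infinitely many $n$. Suppose that the variables $v_n(g)$ are tight and that $v_n(g\oplus g')-v_n(g)\oplus v_n(g')\to0$ in probability. Then, along a subsequence, there are linear forms $\ell_n$, bounded in $L^2$, such that $v_n(g)-\ell_n(g)\to0$ in probability.
\end{lem}

\begin{proof}
We may assume that $v_n(g)$ converges in law to a variable $Z$. If $Z'$ is an independent copy, then $Z\oplus Z'$ has the law of $Z$. The characteristic function $\psi\ge0$ of $Z-Z'$ therefore satisfies $\psi(t)=\psi(t/\sqrt2)^2$. Fix $t\ne0$ with $\psi(t)>0$. For all $k\ge1$,
\[
2^k\big(1-\psi(2^{-k/2}t)\big)=2^k\big(1-\psi(t)^{2^{-k}}\big)\le-\log\psi(t).
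\]
By Fatou's lemma, $Z-Z'$ has finite variance, and hence so does $Z$.

Truncate $v_n$ at levels $\pm T_n$, where $T_n\to\infty$ so slowly that the second moments of the truncations converge to $\EE Z^2$. This alters $v_n$ only on sets of probability tending to $0$. We may thus assume that the variables $v_n(g)^2$ are uniformly integrable, so that the convergence in the hypothesis holds in $L^2$.

Let $v_n=\sum_{k\ge0}v_n^{(k)}$ be the expansion of $v_n$ into Hermite components of degree $k$. The conditional expectation of $v_n(g\oplus g')-v_n(g)\oplus v_n(g')$ given $g$ is
\[
(1-\sqrt2)\,v_n^{(0)}+\sum_{k\ge2}\big(2^{-k/2}-2^{-1/2}\big)v_n^{(k)}(g).
\]
This tends to $0$ in $L^2$, and all of the displayed coefficients exceed $1/5$ in absolute value. Hence $v_n-v_n^{(1)}\to0$ in $L^2$, and we take $\ell_n:=v_n^{(1)}$.
\end{proof}

\end{document}
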